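\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\An}{\mathbb A}
\newcommand{\Hi}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\Ho}{\mathcal O}
\newcommand{\A}{\mathfrak A}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ii}{\mathrm i}
\newcommand{\hh}{\mathsf h}
\newcommand{\Uq}{U_q(\widehat{\mathfrak{sl}}_2)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Completeness of $q$-vertex operators and the spectrum
of the antiferromagnetic XXZ chain}
\end{center}
\begin{center}
Claude\\
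Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the level one vertex operators of the quantum affine algebra $\Uq$, with $q$ a real
number in $(-1,0)$, as operators on Hilbert space. We prove that the Hilbert--Schmidt operators
on the level one modules form two copies of the Fock space of a Zamolodchikov--Faddeev algebra.
This is the completeness conjecture of Davies, Foda, Jimbo, Miwa and Nakayashiki. We then prove
that their description of the infinite XXZ chain is exact for every anisotropy $\Delta<-1$.
The chain has exactly two pure ground states, the level one modules are their half-chain state
spaces, and the excitations are precisely the multi-spinon states. This determines the spectrum
with its multiplicities, and in particular the exact gap.
\end{abstract}

\section{Introduction}

The vertex operators of quantum affine algebras, introduced in \cite{fj} and \cite{fr}, gave rise
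to two programs. The first is to find the algebraic structure which they generate. This is the
theory of quantum vertex algebras (see \cite{ek}, \cite{li1}, \cite{li2}), and such algebras have
been associated to quantum affine algebras for formal $q$ in \cite{kozic}, \cite{jklt},
\cite{kong1} and at roots of unity in \cite{kong2}. The second program, a main motivation for the
first, is to solve massive lattice models by representation theory, in the way that ordinary vertex
operators solve conformal field theories. It was proposed by Davies, Foda, Jimbo, Miwa and
Nakayashiki \cite{dfjmn} and developed in the book \cite{jm}. Here $q$ has to be a number,
as it is in Li's paper \cite{li2}. The algebraic identities of this program are theorems, but the
statements which tie them to the lattice were left as hypotheses and conjectures.

In this paper we prove these statements for the basic example, the XXZ chain, in the whole
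massive antiferromagnetic regime.

Let us describe the results in more detail. Fix $\lambda>0$ and put $x=e^{-\lambda}$, $q=-x$.
The chain has the formal Hamiltonian $\sum_{j\in\Z}\hh_j$, where
\begin{equation}\label{exxz}
\hh_j=-\tfrac12\left(\sigma^1_j\sigma^1_{j+1}+\sigma^2_j\sigma^2_{j+1}
+\Delta\,\sigma^3_j\sigma^3_{j+1}\right),\qquad \Delta=\frac{q+q^{-1}}2=-\cosh\lambda,
\end{equation}
and $\sigma^1,\sigma^2,\sigma^3$ are the Pauli matrices. (Rotating every second spin gives the
usual antiferromagnet with anisotropy $\cosh\lambda>1$.) Let $L_0,L_1$ be the two level one
integrable modules of $\Uq$, with principal degree operator $D$. The proposal of \cite{dfjmn} is
that $L_i$ is the state space of half of the chain, that $L_j\otimes L_i^*$ is that of the whole
chain, that the ground states are given by $x^D$, and that the vertex operators of type II create
a complete set of excited states. Let $\Hi_i$ be the Hilbert completion of $L_i$, and let $\K$ be
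the space of Hilbert--Schmidt operators on $\Hi_0\oplus\Hi_1$. We prove the following for every
$\lambda>0$.
\begin{enumerate}
\item Products of type II operators applied to $x^D$ define a unitary map from two copies of a
Zamolodchikov--Faddeev Fock space onto $\K$. It diagonalizes the transfer matrix of the six-vertex
model (Theorem \ref{tcomplete}).
\item The operators $x^D|_{\Hi_i}$ define pure ground states $\omega_0,\omega_1$ of the infinite
chain, and every ground state is a convex combination of these two. The observables of a half
chain act irreducibly on $\Hi_i$, and the reduced density matrix of $\omega_i$ is proportional to
$x^{2D}$ (Theorems \ref{tspectrum} and \ref{tground}).
\item The Hamiltonian in the GNS representation of $\omega_i$ is unitarily equivalent to
multiplication by $\varepsilon(e^{\ii\theta_1})+\cdots+\varepsilon(e^{\ii\theta_n})$ on
\begin{equation}\label{emodel}
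\bigoplus_{n=0,2,4,\dots}L^2\bigl(\{0<\theta_1<\cdots<\theta_n<\pi\}\bigr)\otimes(\C^2)^{\otimes n},
\end{equation}
where
\begin{equation}\label{eenergy}
\varepsilon(\xi)=\sinh\lambda\,\sum_{k\in\Z}\frac{(-1)^k\xi^{2k}}{\cosh k\lambda}.
\end{equation}
So the spectrum above the ground state is purely absolutely continuous, and the gap equals
$2\sinh\lambda\,\prod_{n\ge1}\tanh^2(n\lambda/2)$ (Theorem \ref{tspectrum}).
\end{enumerate}

Our starting point is the example in Section 5 of \cite{li2} (see also \cite{bp}). There a special
deformed Virasoro algebra is shown to be governed by a Clifford vertex superalgebra, and its
modes satisfy
\begin{equation}\label{eclifford}
T_mT_{-m}+T_{-m}T_m=2(p^m+p^{-m}).
\end{equation}
Suppose that $0<p<1$ and $T_m^\dagger=T_{-m}$. Then (\ref{eclifford}) forces the modes to be
bounded. Moreover it is solved by $T_m=\sqrt2\,(p^{m/2}a_{-m}^\dagger+p^{-m/2}a_m)$ with fermionic
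oscillators $a_m$, a creation part plus an annihilation part. We show that both features persist
for the interacting type II operators. Their modes satisfy a relation like (\ref{eclifford}), with
a structure function whose coefficients are all positive, and so they are bounded. A residue
computation splits them into creation and annihilation parts. Translation along the chain then
identifies the two inner products, and completeness follows from an irreducibility argument.
Neither the Bethe ansatz nor a small parameter is used.

The energies (\ref{eenergy}) were predicted by the Bethe ansatz (see \cite{dcg}, \cite{jkm}), and
the density matrix $x^{2D}$ by Baxter's corner transfer matrix \cite{baxter}. Among rigorous
results, the closest are the following. An algebraic counterpart of completeness, which describes
a filtration of $L_j\otimes L_i^*$ by extremal weight modules, was obtained in \cite{fjkmmt}.
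Etingof \cite{etingof} proved a different conjecture of \cite{dfjmn}, on long products of type I
operators. The static correlation functions of \cite{jm} were recovered from the Bethe ansatz in
\cite{kmt}, and the condensation of Bethe roots used there was proved in \cite{kozlowski}. N\'eel
order for all $\Delta<-1$ was established by probabilistic methods in \cite{adw}, and non-periodic
ground states were excluded for large $|\Delta|$ in \cite{matsui}. Plancherel formulas are known
above ferromagnetic ground states, where the number of reversed spins is finite (see \cite{bt}).
We know of no earlier proof of completeness above the antiferromagnetic ground states, nor of the
classification of ground states for all $\Delta<-1$.

Several ideas are borrowed. The operators $T(\zeta)$, the vectors $x^D$, the action of the spin
operators and the candidate eigenvectors all come from \cite{dfjmn} and \cite{jm}. The Fock space
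is that of \cite{lm}, and fields of the form ``creation plus annihilation'' on it are the
wedge-local fields of Schroer \cite{schroer} and Lechner \cite{lechner}. The residue computation
is modeled on Smirnov's annihilation pole axiom \cite{smirnov}. Lukyanov \cite{lukyanov}
interpreted the deformed Virasoro algebra as a Zamolodchikov--Faddeev algebra. The passage from
Cuntz relations to states of a spin chain is standard (see \cite{bjkw}).

The plan is as follows. Section 2 is preliminary and contains the algebraic input. In Section 3
we prove that the vertex operators give bounded operators, and in Section 4 we prove completeness.
In Section 5 we identify the XXZ dynamics, and in Section 6 we classify the ground states.

\section{Level one modules and their vertex operators}

In this section we fix conventions, quote the known two-point identities, and derive from them
the structure of the $n$-point functions.

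Throughout, $\T$ is the unit circle, and integrals over $\T^n$ use the normalized Haar measure.
Inner products are conjugate-linear in the first argument. Set
$$(z)_\infty=\prod_{k\ge0}(1-x^{4k}z),\qquad g=\frac{(x^2)_\infty}{(x^4)_\infty},\qquad
\An=\{\xi\in\C\mid 1\le|\xi|\le x^{-1}\}.$$

Let $e_i,f_i,t_i^{\pm1}$ $(i=0,1)$ be the Chevalley generators of $\Uq$, with
$[e_i,f_j]=\delta_{ij}(t_i-t_i^{-1})/(q-q^{-1})$ as in \cite{jm}. Let $L_i$ be the irreducible
module with highest weight $\Lambda_i$ and highest weight vector $v_i$. Put $L=L_0\oplus L_1$,
let $\Pi_i$ be the projection onto $L_i$, and put $\Sigma=\Pi_0-\Pi_1$. The degree operator is
defined by $Dv_i=0$ and $[D,f_j]=f_j$. For every $q\in(-1,0)$ one has (see \cite{fj}, \cite{jm})
\begin{equation}\label{echar}
\tr_{L_i}y^D=\prod_{n\ge1}(1+y^n)\qquad(|y|<1).
\end{equation}

\begin{lem}\label{lpositive}
There is a unique Hermitian form on $L$ for which $v_0,v_1$ are orthonormal, $t_i^\dagger=t_i$
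and $f_i^\dagger=qt_i^{-1}e_i$. It is positive definite, and $D,\Pi_0,\Pi_1$ are symmetric.
\end{lem}

\begin{proof}
Everything but positivity is standard for contravariant forms on irreducible highest weight
modules. Consider the Gram matrix of all vectors $f_{j_1}\cdots f_{j_d}v_i$ with $d$ fixed. It is
continuous in $q\in(-1,0)$ and has constant rank by (\ref{echar}), so it has constant signature.
On each weight space our form is an even power of $q$ times Kashiwara's form, which is defined by
$f_i^\dagger=q^{-1}t_ie_i$. Over $\mathbb Q(q)$, the Gram matrix of Kashiwara's form in a lift of
the crystal basis is regular at $q=0$ and equals the identity there \cite{kashiwara}. So the form
is positive definite for $q$ near $0$, and hence for all $q\in(-1,0)$.
\end{proof}

The vertex operators of types I and II are series
$$\Phi_\mu(\zeta)=\sum_{n\in\Z}\Phi_{\mu,n}\zeta^{-n},\qquad
\Psi_\mu(\zeta)=\sum_{n\in\Z}\Psi_{\mu,n}\zeta^{-n}\qquad(\mu=\pm),$$
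whose $n$-th modes map $L_i$ to $L_{1-i}$ and lower the degree by $n$. They exist and are uniquely
determined by the normalization
$$\la v_1,\Phi_-v_0\ra=\la v_0,\Phi_+v_1\ra=g^{1/2},\qquad
\la v_1,\Psi_+v_0\ra=\la v_0,\Psi_-v_1\ra=g^{-1/2}$$
and the following intertwining relations, in which $s=+$ for $i=1$ and $s=-$ for $i=0$:
\begin{equation}\label{etypeI}
\begin{gathered}
t_i\Phi_{\pm s}=q^{\mp1}\Phi_{\pm s}t_i,\qquad [\Phi_s,e_i]=\zeta t_i\Phi_{-s},\qquad
[\Phi_{-s},e_i]=0,\\
\Phi_sf_i=q^{-1}f_i\Phi_s,\qquad \Phi_{-s}f_i=qf_i\Phi_{-s}+\zeta^{-1}\Phi_s,
\end{gathered}
\end{equation}
\begin{equation}\label{etypeII}
\begin{gathered}
t_i\Psi_{\pm s}=q^{\pm1}\Psi_{\pm s}t_i,\qquad [f_i,\Psi_s]=\zeta^{-1}\Psi_{-s}t_i^{-1},\qquad
[f_i,\Psi_{-s}]=0,\\
e_i\Psi_s=q\Psi_se_i,\qquad e_i\Psi_{-s}=q^{-1}\Psi_{-s}e_i+\zeta\Psi_s.
\end{gathered}
\end{equation}
In the notation of \cite{jm} these are $g^{1/2}\Phi_\mu(\zeta)$ and $g^{-1/2}\Psi^*_\mu(\zeta)$.

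Define
$$\alpha(r)=\frac{(x^6r^2)_\infty}{(x^4r^2)_\infty},\quad
\beta(r)=\frac{(r^2)_\infty}{(x^{-2}r^2)_\infty},\quad
\gamma(r)=\frac{(-x^3r^2)_\infty}{(-xr^2)_\infty},\quad
\tau(r)=\frac{\gamma(1/r)}{r\,\gamma(r)}.$$
The six-vertex $R$-matrix, in the basis $++,+-,-+,--$, is
$$\check R(r)=\begin{pmatrix}a&&&\\&c&b&\\&b&c&\\&&&a\end{pmatrix},\qquad
\begin{pmatrix}a\\b\\c\end{pmatrix}
=\frac{\alpha(r)}{\alpha(1/r)}\cdot\frac{r}{r^2-x^2}
\begin{pmatrix}1-x^2r^2\\x(r^2-1)\\(1-x^2)r\end{pmatrix}.$$
It satisfies the Yang--Baxter equation, $\check R(1)=1$ and $\check R(r)\check R(1/r)=1$, and it is
unitary for $r\in\T$.

The following was proved in \cite{dfjmn}; see Chapter 6 and the Appendix of \cite{jm} for the
present conventions. Matrix elements are taken between vectors of $L$.

\begin{thm}\label{tknown}
Put $r=\zeta_2/\zeta_1$.

(1) Every matrix element of $\Phi_\mu(\zeta_1)\Phi_\nu(\zeta_2)$ is $\alpha(r)$ times a Laurent
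polynomial in $\zeta_1,\zeta_2$. The same holds for $\Psi_\mu(\zeta_1)\Psi_\nu(\zeta_2)$ with
$\beta(r)$, and for $\Phi_\mu(\zeta_1)\Psi_\nu(\zeta_2)$ and $\Psi_\mu(\zeta_1)\Phi_\nu(\zeta_2)$
with $\gamma(r)$.

(2) As identities between these meromorphic matrix elements,
\begin{align}
\Phi_\mu(\zeta_1)\Phi_\nu(\zeta_2)
&=\sum_{\mu',\nu'}\check R(r)_{\mu\nu,\mu'\nu'}\,\Phi_{\mu'}(\zeta_2)\Phi_{\nu'}(\zeta_1),\label{eII}\\
\Psi_\mu(\zeta_1)\Psi_\nu(\zeta_2)
&=-\sum_{\mu',\nu'}\check R(1/r)_{\mu\nu,\mu'\nu'}\,\Psi_{\mu'}(\zeta_2)\Psi_{\nu'}(\zeta_1),\label{eIIII}\\
\Phi_\mu(\zeta_1)\Psi_\nu(\zeta_2)&=\tau(1/r)\,\Psi_\nu(\zeta_2)\Phi_\mu(\zeta_1).\label{emixed}
\end{align}

(3) In the same sense,
\begin{gather}
\sum_\mu\Phi_{-\mu}(\zeta/x)\Phi_\mu(\zeta)=1,\qquad
\Phi_\mu(\zeta)\Phi_{-\nu}(\zeta/x)=\delta_{\mu\nu},\label{einversion}\\
\lim_{r\to x}(1-r/x)\Psi_\mu(\zeta_1)\Psi_{-\nu}(\zeta_2)=\tfrac12\delta_{\mu\nu}.\label{epole}
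\end{gather}
\end{thm}

\begin{rem}
Relations (\ref{etypeI}) and (\ref{etypeII}) reduce these statements to matrix elements between
highest weight vectors. To help in comparing conventions, we list the nonzero expectation values
in $v_0$. Those in $v_1$ are obtained by reversing all signs $\pm$.
\begin{gather*}
\la\Phi_+\Phi_-\ra=g\alpha,\quad \la\Phi_-\Phi_+\ra=gxr\alpha,\quad
\la\Psi_-\Psi_+\ra=\beta/g,\quad \la\Psi_+\Psi_-\ra=r\beta/(gx),\\
\la\Phi_+\Psi_+\ra=\la\Psi_-\Phi_-\ra=\gamma,\qquad
\la\Phi_-\Psi_-\ra=\la\Psi_+\Phi_+\ra=r\gamma.
\end{gather*}
\end{rem}

We shall use some elementary properties of $\tau$. It is odd, and its product formula gives
\begin{equation}\label{etau}
\tau(1/\xi)=\tau(\xi/x)=\tau(\xi)^{-1},\qquad
-\sinh\lambda\cdot\xi\tau'(\xi)/\tau(\xi)=\varepsilon(\xi)\quad(\xi\in\T),
\end{equation}
with $\varepsilon$ as in (\ref{eenergy}). The function $\tau$ is holomorphic near $\An$, and its only
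zeros in $\An$ are the simple zeros $\pm\ii x^{-1/2}$. It has modulus $1$ on the boundary of $\An$,
so $|\tau|<1$ in the interior. The series (\ref{eenergy}) is, up to scaling and a shift, the Fourier
series of Jacobi's function $\mathrm{dn}$ with nome $x$. Hence $\varepsilon(\T)=[m_-,m_+]$, where
\begin{equation}\label{emass}
m_\pm=\sinh\lambda\,\Bigl(\sum_{k\in\Z}(\pm1)^kx^{k^2}\Bigr)^2,\qquad
m_-=\sinh\lambda\,\prod_{n\ge1}\tanh^2(n\lambda/2)>0.
\end{equation}

\begin{lem}\label{ladjoint}
We have $\Phi_{\mu,n}^\dagger=x^{-n}\Phi_{-\mu,-n}$, $\Psi_{\mu,n}^\dagger=x^{-n}\Psi_{-\mu,-n}$, and
$\Psi_\mu(-\zeta)=\mu\Psi_\mu(\zeta)\Sigma$.
\end{lem}

\begin{proof}
Put $B_\mu=\sum_n\Phi_{\mu,n}^\dagger\eta^{-n}$. As $e_i^\dagger=q^{-1}f_it_i$, the adjoints of
(\ref{etypeI}) read
\begin{gather*}
t_iB_{\pm s}=q^{\pm1}B_{\pm s}t_i,\qquad [B_{-s},e_i]=(x\eta)^{-1}t_iB_s,\qquad [B_s,e_i]=0,\\
B_{-s}f_i=q^{-1}f_iB_{-s},\qquad B_sf_i=qf_iB_s+x\eta B_{-s}.
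\end{gather*}
These are the relations of $\Phi_{-\mu}(1/(x\eta))$, and the normalizations agree. By uniqueness
$B_\mu=\Phi_{-\mu}(1/(x\eta))$. In the same way, the adjoints of (\ref{etypeII}) are the relations
of $\Psi_{-\mu}(1/(x\eta))$. Finally, the series $\mu\Psi_\mu(-\zeta)\Sigma$ satisfy (\ref{etypeII})
and the normalization, which gives the last assertion.
\end{proof}

By the last assertion, on each $L_i$ one of $\Psi_\pm$ has only even modes and the other has only
odd modes. So nothing is lost in passing to the single field
\begin{equation}\label{epsi}
\psi(\xi)=\Psi_+(\xi)+\Psi_-(\xi)=\sum_{n\in\Z}\psi_n\xi^{-n},\qquad \psi_n^\dagger=x^{-n}\psi_{-n}.
\end{equation}
Let $F$ be a function of $\xi_1,\dots,\xi_n$ and let $1\le j<n$. Write $F^+$ and $F^-$ for its even
and odd parts under the simultaneous change of sign of $\xi_j$ and $\xi_{j+1}$, and set
\begin{equation}\label{eRj}
\begin{split}
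(R_jF)(\xi_1,\dots,\xi_n)={}&-(b+c)(\xi_j/\xi_{j+1})\,F^+(\dots,\xi_{j+1},\xi_j,\dots)\\
&-a(\xi_j/\xi_{j+1})\,F^-(\dots,\xi_{j+1},\xi_j,\dots).
\end{split}
\end{equation}
For $u,v\in L$ and $n\ge0$, define
$$F^n_{u,v}(\xi_1,\dots,\xi_n)=\la u,\psi(\xi_1)\cdots\psi(\xi_n)\,x^Dv\ra.$$
The next result is of a familiar kind. Its proof starts with the argument by which quasi
$\mathcal S_{trig}$-locality implies quasi compatibility in \cite{li1}.

\begin{prop}\label{pnpoint}
The series $F^n_{u,v}$ is $\prod_{j<k}\beta(\xi_k/\xi_j)$ times a Laurent polynomial. The resulting
meromorphic function is analytic near $\T^n$ and has the following properties.

(1) $R_jF^n_{u,v}=F^n_{u,v}$ for $1\le j<n$.

(2) It has no pole along $\xi_1=-\xi_2/x$, and
$$\lim_{\xi_1\to\xi_2/x}\Bigl(1-\frac{\xi_2}{x\xi_1}\Bigr)F^n_{u,v}(\xi_1,\dots,\xi_n)
=F^{n-2}_{u,v}(\xi_3,\dots,\xi_n).$$

(3) $\overline{F^n_{v,u}(\xi_1,\dots,\xi_n)}=F^n_{u,v}(\xi_n,\dots,\xi_1)$ on $\T^n$.
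\end{prop}

\begin{proof}
We may take $u,v$ homogeneous. Let $G$ be the $(\C^2)^{\otimes n}$-valued formal series with
components
$$\prod_{j<k}\beta(\xi_k/\xi_j)^{-1}\,\la u,\Psi_{\mu_1}(\xi_1)\cdots\Psi_{\mu_n}(\xi_n)v\ra.$$
It is homogeneous, and its exponents of $\xi_n$ are bounded below. By Theorem \ref{tknown} (1):
\begin{itemize}
\item[$(*)$] each coefficient of $G$ with respect to the variables other than $\xi_j,\xi_{j+1}$ is
a Laurent polynomial in $\xi_j,\xi_{j+1}$.
\end{itemize}
Since
\begin{equation}\label{ealphabeta}
\alpha(r)\beta(r)=\frac{1-r^2}{(1-r^2/x^2)(1-x^2r^2)},
\end{equation}
the matrix $C(r)=-\beta(r)^{-1}\beta(1/r)\check R(1/r)$ is rational. Choose a polynomial $p\ne0$
such that $pC$ is polynomial. Then (\ref{eIIII}) gives the identity of formal series
\begin{equation}\label{eformal}
p(r)\,G=(pC)(r)_{j,j+1}\,G(\dots,\xi_{j+1},\xi_j,\dots),\qquad r=\xi_{j+1}/\xi_j.
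\end{equation}
Put $\tilde G=\prod_{j<k}p(\xi_k/\xi_j)\,G$. Moving any $\xi_j$ to the last place by
(\ref{eformal}), we see that its exponents in $\tilde G$ are bounded below. Being homogeneous,
$\tilde G$ is a Laurent polynomial. So $G$ is the expansion of a rational function. This function
satisfies (\ref{eformal}), and its poles in $(\C^\times)^n$ lie on divisors $\xi_k/\xi_j={\rm const}$.
There is no such pole for $k=j+1$, because $(*)$ shows that $\tilde G/p(\xi_{j+1}/\xi_j)$ is
already a Laurent polynomial. For $k>j+1$ we move $\xi_j$ next to $\xi_k$ by (\ref{eformal}). The
matrices used do not involve $\xi_k$, so again there is no pole. Thus $G$ is a Laurent polynomial.
The poles of $\beta$ have modulus $x,x^{-1},x^{-3},\dots$, so $F^n_{u,v}$ is analytic near $\T^n$.

By Lemma \ref{ladjoint}, the even part of $\psi(\xi_j)\psi(\xi_{j+1})$ is $\sum_\mu\Psi_\mu\Psi_{-\mu}$
and the odd part is $\sum_\mu\Psi_\mu\Psi_\mu$. So (1) follows by summing the components of
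(\ref{eformal}). For $n=2$, (2) follows from (\ref{epole}) and
$\psi(-\xi)=\sum_\mu\mu\Psi_\mu(\xi)\Sigma$. For general $n$, $(*)$ allows us to substitute
$\xi_1=\pm\xi_2/x$ in $G$ coefficient by coefficient, which reduces (2) to the case $n=2$.
Finally, (\ref{epsi}) and $x^D\psi(\xi)=\psi(x\xi)x^D$ give
$\overline{F^n_{v,u}(\xi_1,\dots,\xi_n)}=F^n_{u,v}(1/\bar\xi_n,\dots,1/\bar\xi_1)$ where the series
converge. Then (3) follows by analytic continuation.
\end{proof}

\section{Some results on boundedness}

In this section we pass to the Hilbert completion $\Hi=\Hi_0\oplus\Hi_1$ of $L$. We show that type
I operators are bounded at each point of $\An$, and that the modes of $\psi$ are bounded and,
together with $\Sigma$, act irreducibly.

\begin{prop}\label{pcuntz}
For $\zeta\in\An$, the matrix elements of $\Phi_\mu(\zeta)$ define an operator on $\Hi$ of norm at
most $1$. For $\zeta\in\T$ we have $\Phi_\mu(\zeta)^\dagger=\Phi_{-\mu}(\zeta/x)$ and
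\begin{equation}\label{ecuntz}
\sum_\mu\Phi_\mu(\zeta)^\dagger\Phi_\mu(\zeta)=1,\qquad
\Phi_\mu(\zeta)\Phi_\nu(\zeta)^\dagger=\delta_{\mu\nu}.
\end{equation}
For $\zeta_1,\zeta_2\in\T$, (\ref{eII}) holds as an identity of bounded operators.
\end{prop}

\begin{proof}
Let $\zeta\in\T$ and $v\in L$. By Lemma \ref{ladjoint}, $\sum_\mu\|\Phi_\mu(\zeta)v\|^2$, summed
degree by degree, is the series $\sum_\mu\la v,\Phi_{-\mu}(\zeta/x)\Phi_\mu(\zeta)v\ra$. The power
series $\alpha(r)$ converges for $|r|<x^{-2}$, and here $r=x$. So the sum is $\|v\|^2$ by
(\ref{einversion}). This proves the first relation in (\ref{ecuntz}), the formula for the adjoint,
and the bound on both boundary circles of $\An$. Since matrix elements of $\Phi_\mu(\zeta)$ are
Laurent polynomials, the maximum principle gives the bound on $\An$. A matrix element of a product
of two bounded operators is the sum of the series over intermediate degrees. The values $r=1/x$ and
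$r\in\T$ also lie in the disc of convergence, so the remaining assertions follow from Theorem
\ref{tknown}.
\end{proof}

Put $\kappa(r)=(1+xr)\alpha(r)=\sum_{l\ge0}\kappa_lr^l$. Then
\begin{equation}\label{ekappa}
(b+c)(r)=\frac{\kappa(r)}{\kappa(1/r)},\qquad \kappa(x)=\frac1g,\qquad
\kappa(r)=(1+xr)\exp\sum_{n\ge1}\frac{x^{4n}r^{2n}}{n(1+x^{2n})}.
\end{equation}
In particular $\kappa_0=1$ and all $\kappa_l$ are positive. The following is the analogue of
(\ref{eclifford}).

\begin{prop}\label{pbounded}
For $m\in\Z$ we have on $L$
\begin{equation}\label{esumrule}
\sum_{l\ge0}\kappa_l\left(\psi_{m-l}\psi_{-m+l}+\psi_{-m-l}\psi_{m+l}\right)=g^{-1}(x^m+x^{-m}).
\end{equation}
Consequently $\psi_m$ is bounded, and $\|\psi_m\|^2\le g^{-1}(1+x^{-2m})$.
\end{prop}

\begin{proof}
Let $v\in L$ be a homogeneous unit vector, and put
$$Q(r)=\kappa(r)\la v,\psi(\xi_1)\psi(\xi_2)v\ra=\kappa(r)\sum_n\la v,\psi_n\psi_{-n}v\ra r^n,
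\qquad r=\xi_2/\xi_1.$$
By (\ref{ealphabeta}), $Q$ is the expansion at $0$ of a rational function whose poles in
$\C^\times$ are simple and lie in $\{x,-x,1/x\}$. By Proposition \ref{pnpoint} and (\ref{ekappa}),
$Q(1/r)=-Q(r)$, there is no pole at $-x$, and $(1-r/x)Q(r)\to1/g$ as $r\to x$. The function
$$Q_0(r)=\frac1g\cdot\frac{1-r^2}{(1-r/x)(1-xr)}=\frac1g\Bigl(1+\sum_{m\ge1}(x^m+x^{-m})r^m\Bigr)$$
has the same properties. So $Q-Q_0$ is a Laurent polynomial which changes sign under $r\mapsto1/r$.
Adding the coefficients of $r^m$ and $r^{-m}$ gives the expectation value of (\ref{esumrule}) in
$v$. As both sides preserve the degree, (\ref{esumrule}) follows.

By (\ref{epsi}), $\psi_n\psi_{-n}=x^{-n}\psi_{-n}^\dagger\psi_{-n}\ge0$. Hence every term on the left
of (\ref{esumrule}) is nonnegative. Keeping only the term $\psi_{-m}\psi_m$ gives
$x^m\psi_m^\dagger\psi_m\le g^{-1}(x^m+x^{-m})$.
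\end{proof}

Let $\Ho$ be the algebra of functions holomorphic near $\An$. For $h=\sum h_m\xi^m\in\Ho$, the series
$\psi(h)=\sum_mh_m\psi_m$ converges absolutely in norm. For $\zeta\in\T$, the function
$\tau_\zeta(\xi)=\tau(\xi/\zeta)$ belongs to $\Ho$.

\begin{lem}\label{lcommute}
For $\zeta\in\T$ and $h\in\Ho$ we have $\Phi_\mu(\zeta)\psi(\tau_\zeta h)=\psi(h)\Phi_\mu(\zeta)$.
\end{lem}

\begin{proof}
Let $u,v\in L$. The power series $\gamma(r)$ converges for $|r|<x^{-1/2}$. So the Laurent series
$F(\xi)=\la u,\Phi_\mu(\zeta)\psi(\xi)v\ra$ and $G(\xi)=\la u,\psi(\xi)\Phi_\mu(\zeta)v\ra$ both
converge near $\T$. There $\tau_\zeta F=G$ by (\ref{emixed}) and (\ref{etau}). The matrix elements
of the two sides of the assertion are $\int_\T\tau_\zeta hF$ and $\int_\T hG$.
\end{proof}

\begin{lem}\label{lirreducible}
A bounded operator on $\Hi$ which commutes with $\Sigma$ and with all $\psi_m$ is a scalar.
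\end{lem}

\begin{proof}
Let $L'$ be the span of the vectors $\psi_{-n_1}\cdots\psi_{-n_k}v_i$ with $k\ge0$, $n_j\ge1$ and
$i=0,1$. On $L_0$ and on $L_1$, each $\psi_n$ is a mode of a single $\Psi_\mu$, so these are weight
vectors. By (\ref{etypeII}), $[f_j,\psi_{-n}]$ acts on a weight vector as a multiple of
$\psi_{-n-1}$. Also $f_{1-i}v_i=0$ and $f_iv_i=g^{1/2}\psi_{-1}v_{1-i}$. Hence $L'$ is stable under
$f_0$ and $f_1$, and $L'=L$.

By (\ref{epsi}), the common kernel in $\Hi$ of the $\psi_n$ with $n>0$ is therefore
$\C v_0+\C v_1$. An operator $X$ as in the statement preserves this kernel. It is diagonal there
because it commutes with $\Sigma$, and scalar there because $\psi_0v_i=g^{-1/2}v_{1-i}$. Since
$L'=L$, it is a scalar on $\Hi$.
\end{proof}

\section{The Zamolodchikov--Faddeev Fock space and completeness}

In this section we identify the Hilbert--Schmidt operators on $\Hi$ with two copies of a Fock
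space.

As $|a|=|b+c|=1$ on $\T$, formula (\ref{eRj}) defines unitary involutions $R_j$ of $L^2(\T^n)$.
They satisfy the braid relations. Indeed, write $F=\sum_\mu F_\mu$ over $\mu\in\{\pm\}^n$, where
$F_\mu$ is multiplied by $(-1)^{n-k}\mu_k$ under $\xi_k\mapsto-\xi_k$. The functions $a,b$ are odd
and $c$ is even. So $R_j$ acts on the vector $(F_\mu)$ by exchanging $\xi_j,\xi_{j+1}$ and then
applying $-\check R(\xi_j/\xi_{j+1})$ in the places $j,j+1$, and the braid relations reduce to the
Yang--Baxter equation.

Let $S_j$ be the complex conjugate of $R_j$, that is, $S_jw=\overline{R_j\bar w}$. Then
\begin{equation}\label{etranspose}
\int_{\T^n}w\cdot R_jF=\int_{\T^n}(S_jw)\cdot F.
\end{equation}
The $S_j$ define a unitary representation of the symmetric group. Let $\F_n\subset L^2(\T^n)$ be the
space of invariants and $P_n$ the orthogonal projection onto it. Put $\F=\bigoplus_{n\ge0}\F_n$,
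with $\F_0=\C{\bf 1}$. For $h\in L^2(\T)$ and $w\in\F_n$, define
$$z^\dagger(h)w=\sqrt{n+1}\,P_{n+1}(h\otimes w),\qquad
z(h)w=\sqrt n\int_\T h(\xi)\,w(\xi,\cdot\,,\dots,\cdot).$$
These operators represent a Zamolodchikov--Faddeev algebra (see \cite{lm}, \cite{lechner}). We
need only the evident facts that $z(h)$ is adjoint to $z^\dagger(\bar h)$, and that both have norm at
most $\sqrt{n+1}\,\|h\|_2$ on $\F_n$. On the algebraic direct sum $\F_{\rm fin}$ of the $\F_n$, define
for $h\in\Ho$
$$\hat\psi(h)=z^\dagger(h)+z(\tilde h),\qquad \tilde h(\xi)=h(\xi/x).$$
Then $\hat\psi(h)=\sum h_m\hat\psi_m$, with norm convergence on each $\F_n$, where
\begin{equation}\label{ehatpsi}
\hat\psi_m=z^\dagger(\xi^m)+x^{-m}z(\xi^m),\qquad \hat\psi_m^\dagger=x^{-m}\hat\psi_{-m}.
\end{equation}
For $\zeta\in\An$, let $M(\zeta)$ act on $\F_n$ as multiplication by $\prod_j\tau(\zeta/\xi_j)$. This
commutes with the $S_j$ since $\tau$ is odd. For $\zeta\in\T$ it is unitary, and (\ref{etau}) gives
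\begin{equation}\label{eM}
M(\zeta)\hat\psi(\tau_\zeta h)=\hat\psi(h)M(\zeta).
\end{equation}

For $u,v\in L$ and $w=(w_n)\in\F_{\rm fin}$, set
$$I_{u,v}(w)=\sum_n\frac1{\sqrt{n!}}\int_{\T^n}w_n\,F^n_{u,v}.$$

\begin{prop}\label{presidue}
For $h_1,\dots,h_k\in\Ho$ we have
$$I_{u,v}\bigl(\hat\psi(h_1)\cdots\hat\psi(h_k){\bf 1}\bigr)=\la u,\psi(h_1)\cdots\psi(h_k)x^Dv\ra.$$
\end{prop}

\begin{proof}
By the convergence statements above we may assume that the $h_j$ are monomials. By induction on
$k$ it then suffices to prove
\begin{equation}\label{estep}
I_{u,v}(\hat\psi_mw)=I_{\psi_m^\dagger u,\,v}(w)\qquad(w\in\F_n).
\end{equation}
Fix $\xi=(\xi_1,\dots,\xi_n)\in\T^n$ with the $\xi_j^2$ distinct. By Proposition \ref{pnpoint},
$F^n_{\psi_m^\dagger u,v}(\xi)$ is the integral of
$$\xi_0^m\,F^{n+1}_{u,v}(\xi_0,\xi)\,\frac{d\xi_0}{2\pi\ii\,\xi_0}$$
over any circle of radius greater than $1/x$. We shrink the circle to $\T$. The only poles crossed
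are at $\xi_0=\pm\xi_j/x$. Let $\rho_j(\xi)$ be the contribution of these two points, so that
\begin{equation}\label econtour}
F^n_{\psi_m^\dagger u,v}(\xi)=\int_{\xi_0\in\T}\xi_0^mF^{n+1}_{u,v}(\xi_0,\xi)+\sum_{j=1}^n\rho_j(\xi).
\end{equation}
By Proposition \ref{pnpoint} (2), $\rho_1(\xi)=x^{-m}\xi_1^mF^{n-1}_{u,v}(\xi_2,\dots,\xi_n)$. As a
function of $\xi$, $F^{n+1}_{u,v}(\xi_0,\xi)$ is fixed by $R_j$, whose coefficients do not involve
$\xi_0$. Taking the residues of this identity at $\xi_0=\pm\xi_{j+1}/x$ gives $\rho_{j+1}=R_j\rho_j$.
Hence $\int w\rho_j=\int w\rho_1$ for all $j$, by (\ref{etranspose}).

Now multiply (\ref{econtour}) by $w/\sqrt{n!}$ and integrate. The first term on the right gives
$I_{u,v}(z^\dagger(\xi^m)w)$, again by (\ref{etranspose}). The $n$ remaining terms give
$x^{-m}I_{u,v}(z(\xi^m)w)$. This is (\ref{estep}).
\end{proof}

Let $\K$ be the space of Hilbert--Schmidt operators on $\Hi$, with $\la X,Y\ra=\tr X^\dagger Y$.
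By (\ref{echar}),
$$\Omega_i=\chi^{-1/2}x^D\Pi_i,\qquad\mbox{where }\ \chi=\prod_{n\ge1}(1+x^{2n}),$$
are orthonormal vectors of $\K$. Following \cite{jm}, define the transfer matrix by
$$T(\zeta)X=\sum_\mu\Phi_\mu(\zeta)\,X\,\Phi_{-\mu}(\zeta)\qquad(\zeta\in\An,\ X\in\K).$$
Let $\zeta\in\T$. Then $T(\zeta)$ is unitary by (\ref{ecuntz}). Since
$\Phi_\mu(\zeta)x^D=x^D\Phi_{-\mu}(\zeta)^\dagger$, relation (\ref{ecuntz}) and Lemma \ref{lcommute} give
\begin{equation}\label{eT}
T(\zeta)\Omega_i=\Omega_{1-i},\qquad T(\zeta)\bigl(\psi(\tau_\zeta h)X\bigr)=\psi(h)\,T(\zeta)X.
\end{equation}

We can now prove the completeness conjecture (see \cite{dfjmn} and Chapter 7 of \cite{jm}).

\begin{thm}\label{tcomplete}
For $i=0,1$ there is a unitary operator $W_i$ from $\F$ onto $\K\Pi_i$ such that
\begin{equation}\label{eW}
\la u,W_i(w)v\ra=\frac1{\sqrt{n!\,\chi}}\int_{\T^n}w\,F^n_{u,v}\qquad(w\in\F_n,\ u\in L,\ v\in L_i).
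\end{equation}
It satisfies $\psi_mW_i(w)=W_i(\hat\psi_mw)$ for $w\in\F_{\rm fin}$, and
\begin{equation}\label{ediagonal}
T(\zeta)W_i=W_{1-i}M(\zeta)\qquad(\zeta\in\An).
\end{equation}
\end{thm}

\begin{proof}
For $h_1,\dots,h_k\in\Ho$, put
\begin{equation}\label{epair}
w=\hat\psi(h_1)\cdots\hat\psi(h_k){\bf 1},\qquad X=\psi(h_1)\cdots\psi(h_k)\Omega_i.
\end{equation}
We first show that $\la\Omega_i,X\ra=\la{\bf 1},w\ra$. By (\ref{eM}) and (\ref{eT}), replacing each
$h_j$ by $\tau^{2l}h_j$ replaces $w$ by $M(1)^{-2l}w$ and $X$ by $T(1)^{-2l}X$. So Proposition
\ref{presidue} gives
$$\la u,(T(1)^{-2l}X)v\ra=\chi^{-1/2}I_{u,v}(M(1)^{-2l}w)\qquad(u\in L,\ v\in L_i,\ l\ge0).$$
Because $\varepsilon>0$, the map $\tau:\T\to\T$ has no critical point. By the Riemann--Lebesgue
lemma, the terms with $n\ge1$ on the right tend to $0$ as $l\to\infty$. Hence the bounded sequence
$T(1)^{-2l}X$ converges weakly in $\K$ to $\la{\bf 1},w\ra\Omega_i$. But its inner product with
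$\Omega_i$ is independent of $l$. This proves the claim.

The operators $\psi_m$ and $\hat\psi_m$ have the same rule for adjoints. By the claim, therefore,
$w\mapsto X$ extends to a well-defined isometry $W_i$ on the span $\F'$ of the vectors $w$ in
(\ref{epair}). Such a vector lies in $\F_{\le k}=\F_0\oplus\cdots\oplus\F_k$, and its component in
$\F_k$ is $\sqrt{k!}\,P_k(h_1\otimes\cdots\otimes h_k)$. By induction, $\F'\cap\F_{\le k}$ is dense in
$\F_{\le k}$. So $W_i$ extends to an isometry $\F\to\K\Pi_i$. Formula (\ref{eW}), the relation with
$\psi_m$, and (\ref{ediagonal}) for $\zeta\in\T$ hold on $\F'$, and they extend by continuity on each
$\F_{\le k}$.

The range of $W_i$ is closed, and it is stable under left multiplication by the $*$-algebra generated
by $\Sigma$ and the $\psi_m$. By Lemma \ref{lirreducible} and the density theorems of von Neumann and
Kaplansky, it is stable under left multiplication by all bounded operators. It thus contains
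$Y\Omega_i$ for every $Y$ of finite rank, and these are dense in $\K\Pi_i$. So $W_i$ is onto.

Finally, take matrix elements of $T(\zeta)$ and $W_{1-i}M(\zeta)W_i^{-1}$ between rank one operators
formed from vectors of $L$. They are continuous on $\An$, holomorphic in the interior, and equal on
$\T$. So they are equal on $\An$.
\end{proof}

Applying $W_i^{-1}$ to rank one operators, we obtain a Plancherel formula.

\begin{coro}
For $u,u'\in L$ and $v,v'\in L_i$,
$$\chi\,\la u,u'\ra\la v',v\ra=\sum_{n\ge0}\frac1{n!}\int_{\T^n}F^n_{u,v}\,\overline{F^n_{u',v'}}.$$
\end{coro}

For example, let all four vectors be $v_0$. Then $F^0=1$ and $F^2=g^{-1}(1+r/x)\beta(r)$. The terms
$n=0,2$ add up to $1+x^2+x^4+2x^6+O(x^8)$, which agrees with $\chi$ to this order.

From now on we use $W_0\oplus W_1$ to identify $\K$ with $\F\otimes\C^2$. We write
$\K_n=\F_n\otimes\C^2$ for the space of $n$ spinons, and $\psi_m$ also for left multiplication by
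$\psi_m$.

\section{The XXZ chain with $\Delta<-1$}

In this section we represent the observables of the infinite chain on $\K$, and we show that the
logarithmic derivative of $T(\zeta)$ generates the XXZ dynamics.

We first recall the standard framework from Sections 5.3 and 6.2 of \cite{br}. Let $\A_{\rm loc}$ be
the algebraic tensor product of copies of ${\rm End}\,\C^2$ indexed by $\Z$, and let $\A$ be its
$C^*$-completion. The derivation $\delta(A)=\ii\sum_j[\hh_j,A]$ of $\A_{\rm loc}$ has a closure
$\bar\delta$, which generates a group of automorphisms $\eta_t$ of $\A$. A state $\omega$ of $\A$ is a
{\em ground state} if $-\ii\,\omega(A^\dagger\delta(A))\ge0$ for all $A\in\A_{\rm loc}$. Every ground
state is invariant under $\eta_t$.

By (\ref{ecuntz}), for $\zeta_1,\dots,\zeta_n\in\T$ the map
$$U(\zeta_n,\dots,\zeta_1):\ v\mapsto\sum_\mu\Phi_{\mu_n}(\zeta_n)\cdots\Phi_{\mu_1}(\zeta_1)v
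\otimes|\mu_n,\dots,\mu_1\ra$$
is unitary from $\Hi$ onto $\Hi\otimes(\C^2)^{\otimes n}$. We regard $\mu_j$ as the spin at site $j$.
For $A$ supported on the sites $1,\dots,n$, put
$$\pi_+(A)=U(1,\dots,1)^\dagger(1\otimes A)\,U(1,\dots,1).$$
This does not depend on $n$. Denote by $\mathcal M$ the $*$-algebra of all such operators $\pi_+(A)$.
Put $\varrho_\zeta(Y)=\sum_\mu\Phi_\mu(\zeta)^\dagger Y\Phi_\mu(\zeta)$, $\varrho=\varrho_1$ and $T=T(1)$.
Then $\varrho(\pi_+(A))=\pi_+(A')$, where $A'$ is $A$ shifted by one site. For bounded $Y$, for $X\in\K$
and for $\zeta\in\T$, (\ref{ecuntz}) gives
\begin{equation}\label{eshift}
T(\zeta)^{-1}\bigl(Y\cdot T(\zeta)X\bigr)=\varrho_\zeta(Y)X,\qquad T\bigl((T^{-1}X)\cdot Y\bigr)=X\varrho(Y).
\end{equation}

Let the matrix unit $E_{\mu\nu}$ at site $1$ act on $\K$ as left multiplication by
$\Phi_\mu(1)^\dagger\Phi_\nu(1)$. Call this operator $E$, and let $E_{\mu\nu}$ at site $j$ act as
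$T^{1-j}ET^{j-1}$. By (\ref{ecuntz}), at site $0$ this is right multiplication by
$\Phi_{-\nu}(1)^\dagger\Phi_{-\mu}(1)$. So by (\ref{eshift}), the sites $j\ge1$ act by left
multiplication through $\pi_+$, and the sites $j\le0$ generate the right multiplications by
$\mathcal M$. In particular site $1$ commutes with all other sites, and by translation any two sites
commute. We obtain a representation $\pi$ of $\A$ on $\K$, in which $T^{-1}\pi(A)T=\pi(A')$. Put
$$\omega_i(A)=\la\Omega_i,\pi(A)\Omega_i\ra.$$
The shift interchanges $\omega_0$ and $\omega_1$.

\begin{prop}\label{pirreducible}
The commutant of $\mathcal M$ is $\C\Pi_0+\C\Pi_1$. Consequently the four subspaces $\Pi_j\K\Pi_i$
carry irreducible and mutually inequivalent representations of $\A$.
\end{prop}

\begin{proof}
Clearly $\Pi_0$ and $\Pi_1$ commute with $\mathcal M$. Let $X$ be in the commutant. Since it commutes
with the first $k$ sites, $X=\varrho^k(X_k)$ for some $X_k$ with $\|X_k\|=\|X\|$. Put
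$\zeta_*=x^{-1/2}$. We have
$$x^{D/2}\Phi_\mu(1)^\dagger=\Phi_{-\mu}(\zeta_*)x^{D/2},\qquad
\Phi_\mu(1)x^{D/2}=x^{D/2}\Phi_\mu(\zeta_*),$$
and therefore
$$x^{D/2}Xx^{D/2}=T(\zeta_*)^k\bigl(x^{D/2}X_kx^{D/2}\bigr).$$
The vectors $x^{D/2}X_kx^{D/2}$ are bounded in $\K$. By (\ref{ediagonal}), $T(\zeta_*)$ preserves
$\K_0$ and $\K_0^\perp$, and its norm on $\K_0^\perp$ is at most $\max_{|\xi|=\zeta_*}|\tau(\xi)|<1$.
Letting $k\to\infty$, we get $x^{D/2}Xx^{D/2}\in\K_0$. This means $X\in\C\Pi_0+\C\Pi_1$.

Thus the weak closure of $\mathcal M$ is $B(\Hi_0)\oplus B(\Hi_1)$. The second assertion follows,
because $\pi(\A_{\rm loc})$ is generated by the left and right multiplications by $\mathcal M$.
\end{proof}

Let $H$ be the self-adjoint operator on $\K$ which acts on $\K_n$ as multiplication by
$\varepsilon(\xi_1)+\cdots+\varepsilon(\xi_n)$. It is bounded on each $\K_n$.

\begin{prop}\label{pdynamics}
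For $A\in\A$ we have $e^{\ii tH}\pi(A)e^{-\ii tH}=\pi(\eta_t(A))$.
\end{prop}

\begin{proof}
At $r=1$ the derivatives of $b/a$ and $c/a$ are $1/\sinh\lambda$ and $\cosh\lambda/\sinh\lambda$.
Comparing with (\ref{exxz}), we get on the sites $j,j+1$
\begin{equation}\label{eRh}
\check R(e^{\ii\theta})=1-\frac{\ii\theta}{\sinh\lambda}(\hh_j+c_0)+O(\theta^2)
\end{equation}
for a real constant $c_0$. Let $\zeta=e^{\ii\theta}$, and let $A$ be supported on the sites
$1,\dots,n-2$. Below, each $U$ has $n+1$ arguments. By definition,
$$\varrho_\zeta(\pi_+(A))=U(1,\dots,1,\zeta)^\dagger\,(1\otimes A')\,U(1,\dots,1,\zeta).$$
By (\ref{eII}), $U(1,\dots,1,\zeta)=(1\otimes\mathcal R)\,U(\zeta,1,\dots,1)$, where $\mathcal R$ is a
product of the $n$ matrices $\check R(\zeta)$ on adjacent sites. By (\ref{eRh}),
$$\mathcal R^\dagger A'\mathcal R=A'+\frac\theta{\sinh\lambda}\,\delta(A')+O(\theta^2).$$
The first two terms are supported on the sites $1,\dots,n$. For any $B$ with this support we have
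$U(\zeta,1,\dots,1)^\dagger(1\otimes B)U(\zeta,1,\dots,1)=\pi_+(B)$. Put $V_\theta=T(e^{\ii\theta})^{-1}T$.
Using (\ref{eshift}), we obtain for $B=A'$
\begin{equation}\label{eV}
V_\theta\,\pi(B)\,V_\theta^{-1}=\pi(B)+\frac\theta{\sinh\lambda}\,\pi(\delta(B))+O(\theta^2)
\end{equation}
in norm. Since $V_\theta$ commutes with $T$, (\ref{eV}) holds for all $B\in\A_{\rm loc}$.

On $\K_n$, $V_\theta$ is multiplication by $\prod_j\tau(e^{-\ii\theta}\xi_j)/\tau(\xi_j)$. By (\ref{etau}),
its derivative at $\theta=0$ is $\ii H/\sinh\lambda$. So for $u\in\K_n$ and $v\in\K_{n'}$,
$$\ii\la Hu,\pi(B)v\ra-\ii\la u,\pi(B)Hv\ra=\la u,\pi(\delta(B))v\ra.$$
By continuity this extends to all $B$ in the domain of $\bar\delta$. For such $B$, the function
$\la e^{\ii tH}u,\pi(\eta_t(B))e^{\ii tH}v\ra$ then has derivative zero, and the assertion follows.
\end{proof}

Our second main result is the following.

\begin{thm}\label{tspectrum}
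Let $\Delta<-1$ and $i\in\{0,1\}$.

(1) The state $\omega_i$ is a pure ground state of the XXZ chain, and its GNS space is $\Pi_i\K\Pi_i$.
The states $\omega_0$ and $\omega_1$ are inequivalent.

(2) The half chain $j\ge1$ acts irreducibly on $\Hi_i$, and for its observables
$$\omega_i(A)=\chi^{-1}\tr_{\Hi_i}\bigl(x^{2D}\pi_+(A)\bigr).$$

(3) The GNS Hamiltonian of $\omega_i$ is unitarily equivalent to multiplication by
$\sum_j\varepsilon(e^{\ii\theta_j})$ on the space (\ref{emodel}). Its spectrum is
$$\{0\}\cup\bigcup_{k\ge1}\,[2km_-,\,2km_+],$$
with $m_\pm$ as in (\ref{emass}). The eigenvalue $0$ is simple, and the rest of the spectrum is purely
absolutely continuous. On the kink sector $\Pi_{1-i}\K\Pi_i$, $H$ is given by the same model with
$n$ odd.
\end{thm}

\begin{proof}
We have $H\ge0$ and $H\Omega_i=0$. By Proposition \ref{pdynamics}, for $A\in\A_{\rm loc}$ the vector
$\pi(A)\Omega_i$ is in the domain of $H$, and
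\begin{equation}\label{eGNS}
H\pi(A)\Omega_i=-\ii\,\pi(\delta(A))\Omega_i.
\end{equation}
So $\omega_i$ is a ground state. The rest of (1) and (2) follows from Proposition \ref{pirreducible}.

By (\ref{eW}), $W_i(\F_n)$ lies in $\Pi_i\K\Pi_i$ for even $n$ and in $\Pi_{1-i}\K\Pi_i$ for odd $n$.
Write $\xi_j=\pm e^{\ii\theta_j}$ with $0\le\theta_j<\pi$. Up to a null set, $\T^n$ is the union of $n!$
regions given by the ordering of the $\theta_j$. The symmetric group, acting through the $S_j$, permutes
the $L^2$-spaces of these regions simply transitively. So restriction to one region, followed by a
rescaling, is a unitary map from $\F_n$ onto the $n$-th summand of (\ref{emodel}). The factor
$(\C^2)^{\otimes n}$ records the $n$ signs. Since $\varepsilon$ is even, real analytic and not constant,
(3) follows.
\end{proof}

\section{Classification of the ground states}

In this section we show that there are no other pure ground states. We prove that any ground state is a
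limit of states on $\K$ with bounded energy, and that such a limit is again given by a density operator
on $\K$, even though spinons may escape to infinity.

Put $z_m=z(\xi^m)$, so that $z_m^\dagger=z^\dagger(\xi^{-m})$. For large $m$, the operator $z_m$
annihilates a spinon far out in the half chain $j\ge1$, in the following sense.

\begin{lem}\label{lfar}
Let $A\in\A_{\rm loc}$ and $N\ge0$. There is a summable sequence $(c_m)_{m\ge0}$ such that for
$u,v\in\K_{\le N}=\K_0\oplus\cdots\oplus\K_N$,
$$\bigl|\la z_m^\dagger u,\pi(A)v\ra-\la u,\pi(A)z_mv\ra\bigr|\le c_m\|u\|\,\|v\|.$$
\end{lem}

\begin{proof}
Let $A$ be supported on the sites $j\le k$, where $k\ge1$. By Lemma \ref{lcommute},
$\psi(\tau^kh)=\varrho^k(\psi(h))$, and this commutes with $\pi(A)$. So the linear map
$h\mapsto[\psi(h),\pi(A)]$ vanishes on $\tau^k\Ho$. It therefore depends only on the derivatives of $h$
of order less than $k$ at the two points $\pm\ii x^{-1/2}$. Taking $h=x^m\xi^m$ gives
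$$\|[x^m\psi_m,\pi(A)]\|=O(m^kx^{m/2})\qquad(m\to\infty).$$
By (\ref{ehatpsi}), $x^m\psi_m-z_m$ and its adjoint have norm $O(x^m)$ on $\K_{\le N}$.
\end{proof}

For the other half chain we use the antiunitary involution $JX=X^\dagger$ of $\K$. It interchanges left
and right multiplications, so $J\pi(\A_{\rm loc})J=\pi(\A_{\rm loc})$. For $w\in L^2(\T^n)$ put
$$w^\#(\xi_1,\dots,\xi_n)=\overline{w(\xi_n,\dots,\xi_1)}.$$
Then $(S_jw)^\#=S_{n-j}w^\#$, so $\#$ commutes with $P_n$. By (\ref{eW}) and Proposition \ref{pnpoint} (3),
\begin{equation}\label{eJ}
JW_i(w)=W_{i+n}(w^\#)\qquad(w\in\F_n),
\end{equation}
where the index $i+n$ is taken modulo $2$.

Call a functional on $\A$ {\em normal} if it has the form $\tr(\rho\,\pi(\cdot))$ with $\rho$ a trace class
operator on $\K$. Normal functionals form a norm closed subspace of $\A^*$. We let operators on $\K$ act on
$\K\otimes\ell^2$ through the first factor.

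\begin{prop}\label{pnormal}
Fix $N$. For $n\le N$, let $\mathcal N_n$ be the weak$^*$ closure of the set of functionals
$\la u,\pi(\cdot)v\ra$, where $u\in\K_n\otimes\ell^2$ and $v\in\K_{\le N}\otimes\ell^2$ have norm at most $1$.
Then every element of $\mathcal N_n$ is normal.
\end{prop}

\begin{proof}
We use induction on $n$. Regard $u$ as an element of $L^2(\T^n)\otimes\C^2\otimes\ell^2$. For $k\ge1$, let
$Q_j^-$, $Q_j^0$, $Q_j^+$ be the projections onto the Fourier modes $\xi_j^m$ with $m<-2k$, $|m|\le2k$,
$m>2k$ respectively. Put $Q_{(k)}=Q_1^0\cdots Q_n^0$. Then
\begin{equation}\label{edecompose}
u=P_nQ_{(k)}u+\sum_{j=1}^n\sum_\pm P_ny_j^\pm,\qquad y_j^\pm=Q_j^\pm Q_{j-1}^0\cdots Q_1^0u.
\end{equation}

We claim that for each $y=y_j^\pm$ there is a functional $\varphi\in\sqrt N\,\mathcal N_{n-1}$ with
\begin{equation}\label{eclaim}
|\la P_ny,\pi(A)v\ra-\varphi(A)|\le d_k(A)\qquad(A\in\A_{\rm loc}),
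\end{equation}
where $d_k(A)$ is independent of $u,v$ and tends to $0$ as $k\to\infty$.

First let $y=y_j^-$. Put $y'=S_1\cdots S_{j-1}y$, so that $P_ny=P_ny'$. By (\ref{eRj}), $y'$ is a finite sum
of terms. Each term is a fixed continuous function on $\T^n$ times $y$ evaluated at a signed permutation of
the variables, with $\pm\xi_1$ in the $j$-th place. Approximate these continuous functions uniformly by
trigonometric polynomials of degree at most $k$. We see that the part of $y'$ involving the modes $\xi_1^m$
with $m\ge-k$ tends to $0$ in norm as $k\to\infty$, uniformly in $u$. The remaining part is
$\sum_{m>k}\xi_1^{-m}\otimes y_m$ with $\sum\|y_m\|^2\le1$, and $P_n$ maps it to
$$n^{-1/2}\sum_{m>k}z_m^\dagger P_{n-1}y_m.$$
By Lemma \ref{lfar}, (\ref{eclaim}) holds with
$$\varphi(A)=n^{-1/2}\sum_{m>k}\la P_{n-1}y_m,\pi(A)z_mv\ra.$$
Parseval's identity gives $\sum_m\|z_mv\|^2\le N$. Absorbing the index $m$ into $\ell^2$, we get
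$\varphi\in\sqrt N\,\mathcal N_{n-1}$.

Next let $y=y_j^+$. Extend $J$ and $\#$ by complex conjugation on $\ell^2$. Then $y^\#$ lies in the range of
$Q^-_{n+1-j}$, and
$$\la P_ny,\pi(A)v\ra=\overline{\la JP_ny,\,(J\pi(A)J)\,Jv\ra}.$$
By (\ref{eJ}), the previous argument applies to the inner product on the right. Applying $J$ once more to the
result proves the claim.

Now let $\omega\in\mathcal N_n$. As $\A$ is separable, $\omega$ is the limit of a sequence
$\la u_l,\pi(\cdot)v_l\ra$. Passing to a subsequence, we may assume that for every $k$ the limits
$$\omega^{(k)}=\lim_l\,\la P_nQ_{(k)}u_l,\pi(\cdot)v_l\ra,\qquad p_k=\lim_l\|Q_{(k)}u_l\|^2$$
exist. On $L^2(\T^n)\otimes\C^2$ the projection $Q_{(k)}$ has finite rank. Let $w_1,\dots,w_s$ be an
orthonormal basis of its range. Then
$$\la P_nQ_{(k)}u_l,\pi(A)v_l\ra=\sum_{j=1}^s\la P_nw_j,\pi(A)v_{l,j}\ra$$
with bounded vectors $v_{l,j}\in\K$. Taking weak limit points of these vectors shows that $\omega^{(k)}$ is
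normal. The projections $Q_{(k)}$ increase with $k$, so
$\|\omega^{(k)}-\omega^{(k')}\|^2\le|p_k-p_{k'}|$, and $p_k$ is increasing and bounded. Hence $\omega^{(k)}$
converges in norm to a normal functional $\omega^{(\infty)}$. For $n=0$ we have $\omega=\omega^{(\infty)}$,
and we are done.

For $n\ge1$, let $\mathcal C$ be the sum of $2n$ copies of the set $\sqrt N\,\mathcal N_{n-1}$. It is
weak$^*$ compact, and by induction it consists of normal functionals. By (\ref{edecompose}) and
(\ref{eclaim}), there are $\varphi_k\in\mathcal C$ with
$$|\omega(A)-\omega^{(k)}(A)-\varphi_k(A)|\le2n\,d_k(A)\qquad(A\in\A_{\rm loc}).$$
Letting $k\to\infty$, we get $\omega-\omega^{(\infty)}\in\mathcal C$. So $\omega$ is normal.
\end{proof}

We come to the last main result.

\begin{thm}\label{tground}
For every $\Delta<-1$, the ground states of the XXZ chain are exactly the states
$t\omega_0+(1-t)\omega_1$ with $0\le t\le1$.
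\end{thm}

\begin{proof}
These states are ground states by Theorem \ref{tspectrum}. Conversely, let $\omega$ be a ground state. Let
$\Lambda$ be a finite interval, and let $H_\Lambda$ be the sum of the $\hh_j$ supported in $\Lambda$.
Write the density matrix of $\omega$ on $\Lambda$ as $\sum_jp_j|j\ra\la j|$ in an orthonormal basis, and put
$K_{jk}=\sqrt{p_j}\,|j\ra\la k|$. Then $\sum K_{jk}^\dagger AK_{jk}=\omega(A)1$ for $A$ supported in $\Lambda$.
Only two of the $\hh_j$ cross the boundary of $\Lambda$, so
$$-\ii\sum_{j,k}\omega_0\bigl(K_{jk}^\dagger\delta(K_{jk})\bigr)
\le\omega(H_\Lambda)-\omega_0(H_\Lambda)+4\|\hh_0\|.$$
The same inequality holds with the roles of $\omega$ and $\omega_0$ interchanged. Its left side is then
nonnegative because $\omega$ is a ground state. Hence
$\omega(H_\Lambda)-\omega_0(H_\Lambda)\le4\|\hh_0\|$.

Let $u_\Lambda\in\K\otimes\ell^2$ be the unit vector with components $\pi(K_{jk})\Omega_0$. Its state agrees
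with $\omega$ on $\Lambda$, and by (\ref{eGNS}) we have $\la u_\Lambda,Hu_\Lambda\ra\le8\|\hh_0\|$. Since
$H\ge nm_-$ on $\K_n$, the component of $u_\Lambda$ orthogonal to $\K_{\le N}\otimes\ell^2$ has norm
$O(N^{-1/2})$, uniformly in $\Lambda$. Let $\Lambda$ increase to $\Z$. We find that $\omega$ is at norm distance
$O(N^{-1/2})$ from the set $\mathcal N_0+\cdots+\mathcal N_N$. By Proposition \ref{pnormal}, $\omega$ is normal.

By Proposition \ref{pirreducible}, $\omega=\tr(\rho\,\pi(\cdot))$ for a unique density operator $\rho$ on $\K$
which preserves the four subspaces $\Pi_j\K\Pi_i$. Since $\omega$ is invariant under $\eta_t$, Proposition
\ref{pdynamics} shows that $\rho$ commutes with $e^{\ii tH}$. The eigenspaces of $\rho$ with nonzero eigenvalue
are finite-dimensional, so they are spanned by eigenvectors of $H$. By Theorem \ref{tspectrum} (3) they lie in
$\C\Omega_0+\C\Omega_1$. As $\rho$ preserves the four subspaces, $\omega$ is a convex combination of $\omega_0$
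and $\omega_1$.
\end{proof}

The inequality which defines ground states passes to limits of ground states of finite chains, and the shift
interchanges $\omega_0$ and $\omega_1$. So we immediately have:

\begin{coro}
Let $\Delta<-1$. Every weak$^*$ limit point of ground states of finite XXZ chains on intervals increasing to
$\Z$, with arbitrary boundary conditions, is a convex combination of $\omega_0$ and $\omega_1$. Translation
invariant ground states of periodic chains converge to $\frac12(\omega_0+\omega_1)$. In particular, their local
correlation functions converge to the average over $i=0,1$ of the vertex operator traces in Theorem
\ref{tspectrum} (2).
\end{coro}

\end{document}
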